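\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Cu}{\mathrm{Cu}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\LDF}{\mathrm{LDF}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Rk}{\mathrm{Rk}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The Blackadar--Handelman conjectures on dimension functions}
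\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The normalized dimension functions on an arbitrary unital C$^*$-algebra are shown to form a Choquet simplex, as conjectured by Blackadar and Handelman in 1982. The proof extends dimension functions to formal differences of Cuntz classes that obey a rank--nullity law. The stable rank one hypothesis of earlier work is replaced by an intertwining argument that costs one extra direct summand. The companion conjecture, that the lower semicontinuous dimension functions are dense, is shown to fail for a simple unital AH algebra with stable rank one and a unique tracial state. As an application of the method, every dimension function is obtained from a rank function on a von Neumann regular ring.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the compact convex set $\DF(A)$ of normalized dimension functions on a unital C$^*$-algebra $A$, that is, the state space of its Cuntz semigroup $\W(A)$. Dimension functions were introduced by Cuntz in \cite{cuntz}. In \cite{BH}, Blackadar and Handelman identified the set $\LDF(A)$ of lower semicontinuous ones with the set of 2-quasitracial states, and they made two conjectures: that $\DF(A)$ is always a Choquet simplex, and that $\LDF(A)$ is always dense in $\DF(A)$. We prove the simplex conjecture and disprove the density conjecture. The terminology of the next two theorems is explained in Section \ref{prelims}.

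\begin{theorem}\label{main}
For every unital C$^*$-algebra $A$, the set $\DF(A)$ is a Choquet simplex. More generally, for every C$^*$-algebra $A$ and every $u\in\Cu(A)$, the states normalized at $u$ on
\[
\Cu(A)_u:=\{x\in\Cu(A)\mid x\leq nu\hbox{ for some }n\in\N\}
\]
form a Choquet simplex.
\end{theorem}

\begin{theorem}\label{counter}
Let $\delta>0$. There exist a simple unital AH algebra $A$ of stable rank one with a unique tracial state $\tau$, an element $a\in A^+$, and $d\in\DF(A)$, such that
\[
d_\tau(a)\leq\delta\quad\hbox{and}\quad d(a)=1.
\]
In particular, $\LDF(A)=\{d_\tau\}$ is not dense in $\DF(A)$.
\end{theorem}

The simplex conjecture was confirmed by Perera in \cite{perera} for C$^*$-algebras of real rank zero and stable rank one. Brown, Perera, and Toms confirmed both conjectures in \cite{BPT} for the simple, exact, finite C$^*$-algebras that absorb the Jiang--Su algebra, and certain continuous fields were treated in \cite{ABPP}. To our knowledge, the strongest earlier result on the simplex conjecture is that of Antoine, Perera, Robert, and Thiel, who proved it in \cite{APRT} for all unital C$^*$-algebras of stable rank one by establishing Riesz interpolation in their Cuntz semigroups. The density conjecture was verified by de Silva in \cite{desilva} for algebras with finite radius of comparison, and under another comparison hypothesis in \cite{APRTultra}.

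Theorem \ref{main} makes no assumption on stable rank, comparison, exactness, separability, or ideals. The following results are obtained in the same generality:
\begin{enumerate}
\item
if $a$ is Cuntz smaller than $b$ then, for every $n$, the sum of $n$ copies of the Hilbert module $\overline{aA}$ embeds in the sum of $n+1$ copies of $\overline{bA}$ (Theorem \ref{implement});

\item
$\W(A)$ is a hereditary subset of $\Cu(A)$ (Corollary \ref{hereditary}), a property obtained under additional hypotheses in \cite{ABP} and \cite{BRTTW};

\item
for unital $A$, there is a ring homomorphism from $A$ into a von Neumann regular ring that identifies $\DF(A)$ with the space of normalized rank functions on that ring (Theorem \ref{regular}). This is a counterpart, for all dimension functions, of the theorem in \cite{BH} that the lower semicontinuous ones come from finite AW$^*$-algebras.
\end{enumerate}

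The method uses formal differences, as does Robert's classification of inductive limits of 1-dimensional noncommutative CW complexes \cite{robert}. There the Cuntz semigroup is enlarged to a semigroup $\Cu^\sim$ of formal differences $[a]-n[1]$. The enlarged invariant has good exactness properties, and these allow a problem to be moved between algebras by adding or removing units and by stable isomorphism. The differences needed here are
\begin{equation}\label{difference}
\left[\begin{pmatrix}a\\ b\end{pmatrix}\right]-[b],
\end{equation}
where $a$ and $b$ are matrices over $A$. One should think of \eqref{difference} as the size of the image under $a$ of the kernel of $b$. These differences satisfy an exact rank--nullity law, and this makes it possible to construct infima as one does for measures. The second statement of Theorem \ref{main} is reduced to the first by Robert's two moves: we pass to a hereditary subalgebra of the stabilization and then add a unit.

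The construction of infima is purely algebraic. In module theory, the passage from rank functions to additive functions on definable subgroups is known, notably from Crawley-Boevey's work \cite{CB} on the integer-valued case (see also \cite{prest}). We give full proofs of this part but claim no novelty for it. That dimension functions are rank functions in the sense of ring theory was observed by Hung and Li in \cite{HL}, who also showed that the converse fails. So it must be proved that the infimum of two dimension functions still respects Cuntz comparison, which is defined through limits. In stable rank one, the setting of \cite{robert} and \cite{APRT}, a theorem of Coward, Elliott, and Ivanescu \cite{CEI} turns Cuntz comparison into an embedding of Hilbert modules. Result (1) above is our substitute for that theorem. The extra summand it requires becomes invisible to a rank function as $n\to\infty$.

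Section \ref{prelims} fixes notation. Section \ref{differences} develops the formal differences over an arbitrary unital ring. The unital case of Theorem \ref{main} is proved in Section \ref{unital} and the general case in Section \ref{general}. Section \ref{simple}, which depends only on Section \ref{prelims}, contains the proof of Theorem \ref{counter}. The regular ring is constructed in Section \ref{regularring}.

\section{Preliminaries}\label{prelims}

\subsection{The semigroups $\W$ and $\Cu$}
All matrices are finite and may be rectangular. For matrices $x$ and $y$ of suitable sizes we write
\[
x\oplus y=\begin{pmatrix}x&0\\0&y\end{pmatrix},\qquad
(x,y)=\begin{pmatrix}x&y\end{pmatrix},\qquad
(x;y)=\begin{pmatrix}x\\ y\end{pmatrix}.
\]

Let $A$ be a C$^*$-algebra. For matrices $x$ and $y$ over $A$, we write $x\precsim y$ if $x=\lim_i p_iyq_i$ for some matrices $p_i$ and $q_i$ over $A$. Identifying $x$ and $y$ when $x\precsim y\precsim x$ gives the ordered semigroup $\W(A)$, with addition $[x]+[y]=[x\oplus y]$. One has $[x]=[x^*]=[x^*x]$, and on positive elements $\precsim$ is the usual Cuntz comparison. We set $\Cu(A)=\W(A\otimes\K)$. Each of its elements is the class of a positive element of $A\otimes\K$.

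Two standard facts will be used (see \cite[Section 2]{rordam}):
\begin{enumerate}
\item[W1] if $D$ is a hereditary subalgebra of $A$, then $\W(D)\to\W(A)$ is an order embedding;
\item[W2] if $a,b\in A^+$, $a\precsim b$, and $\epsilon>0$, then $(a-\epsilon)_+=r^*br$ for some $r\in A$.
\end{enumerate}
By W1, we may regard $\W(A)$ as a subsemigroup of $\Cu(A)$.

\subsection{Dimension functions}
Let $A$ be unital. A \emph{dimension function} on $A$ is an additive, order preserving map $d\colon\W(A)\to[0,\infty)$. We write $d(x)$ for $d([x])$. The dimension functions form a cone, and $\DF(A)$ is the base of this cone given by $d(1)=1$. By \cite[Theorem II.2.2]{BH}, the lower semicontinuous elements of $\DF(A)$ are exactly the maps
\[
d_\tau(a)=\lim_n\tau(a^{1/n})\qquad(a\geq0),
\]
with $\tau$ a 2-quasitracial state. If $A$ is exact, every such $\tau$ is a trace \cite{haagerup}.

For arbitrary $A$ and $u\in\Cu(A)$, let $\St(A,u)$ denote the set of additive, order preserving maps $d\colon\Cu(A)_u\to[0,\infty)$ with $d(u)=1$. Both $\DF(A)$ and $\St(A,u)$ are compact and convex in the topology of pointwise convergence.

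\subsection{Choquet simplices}\label{simplices}
A convex cone $C$ with $C\cap(-C)=\{0\}$ is ordered by setting $\rho\sqsubseteq\sigma$ if $\sigma-\rho\in C$. It is a \emph{lattice cone} if any two of its elements have an infimum for this order. A compact convex base of $C$ is a Choquet simplex exactly when $C$ is a lattice cone. We count the empty set as a simplex. Closed faces of Choquet simplices are Choquet simplices (see \cite[Chapter 10]{goodearl}).

A subcone $C'\subseteq C$ is \emph{hereditary} if $\rho,\sigma\in C$ and $\rho+\sigma\in C'$ imply $\rho,\sigma\in C'$. In that case the order of $C'$ is the restriction of the order of $C$, and $C'$ contains everything below one of its elements. Hence a hereditary subcone of a lattice cone is a lattice cone.

\section{Formal differences of ranks}\label{differences}

In this section $R$ is a unital ring.

\subsection{Rank functions and definable subspaces}
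A (Sylvester) \emph{rank function} on $R$ is a map $\rho$ from the matrices over $R$ to $[0,\infty)$ such that
\begin{enumerate}
\item[R1] $\rho(xy)\leq\min(\rho(x),\rho(y))$,
\item[R2] $\rho(x\oplus y)=\rho(x)+\rho(y)$,
\item[R3] $\rho\left(\begin{smallmatrix}x&z\\0&y\end{smallmatrix}\right)\geq\rho(x)+\rho(y)$
\end{enumerate}
(see \cite[Chapter 7]{schofield}). It is \emph{normalized} if $\rho(1)=1$. Let $\Rk(R)$ denote the cone of all rank functions. By R1, a rank function is unchanged by invertible row and column operations and by adjoining zero rows or columns. By R2, it then vanishes on zero matrices.

Let $a$ and $b$ be matrices over $R$ of sizes $n\times m$ and $k\times m$. We denote by $a(\ker b)$ the assignment that sends each left $R$-module $M$ to the subgroup
\[
\{ay\mid y\in M^m,\ by=0\}
\]
of $M^n$. Let us call such an assignment a \emph{definable subspace} of size $n$. (These are the pp-definable subgroups of \cite{prest}.) Equalities, inclusions, sums, intersections, images, and preimages are understood module by module. In particular, $P\subseteq Q$ means that $P(M)\subseteq Q(M)$ for all $M$. Examples are $\im a=a(\ker0)$ and $\ker b=1(\ker b)$.

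\begin{lemma}\label{closure}
Let $P$ and $Q$ be definable subspaces and let $c$ be a matrix. Whenever the sizes match, the following are definable:
\[
P\oplus Q,\quad cP,\quad P\cap\ker c,\quad P+Q,\quad P\cap c^{-1}Q,\quad P\cap Q.
\]
\end{lemma}

\begin{proof}
If $P=a(\ker b)$ and $Q=a'(\ker b')$, then $P\oplus Q=(a\oplus a')(\ker(b\oplus b'))$ and
\begin{equation}\label{imker}
cP=ca(\ker b),\qquad P\cap\ker c=a(\ker(ca;b)).
\end{equation}
Next, $P+Q=(1,1)(P\oplus Q)$ and $P\cap c^{-1}Q=(1,0)\big((P\oplus Q)\cap\ker(c,-1)\big)$. Taking $c=1$ gives $P\cap Q$.
\end{proof}

\subsection{Length functions}
A \emph{length function} is a real-valued function $\lambda$ on the definable subspaces such that
\begin{enumerate}
\item[L1] $\lambda(P)\leq\lambda(Q)$ whenever $P\subseteq Q$,
\item[L2] $\lambda(P)=\lambda(cP)+\lambda(P\cap\ker c)$ for all $P$ and $c$ of matching sizes.
\end{enumerate}
Taking $c=1$ in L2 shows that $\lambda(0)=0$. Hence $\lambda\geq0$, and $\lambda(cP)=\lambda(P)$ if $c$ is left invertible. Applying L2 to $P\oplus Q$ and $c=(0,1)$, we get $\lambda(P\oplus Q)=\lambda(P)+\lambda(Q)$. If $P$ and $Q$ have the same size, we may apply L2 to $P\oplus Q$ and $c=(1,-1)$. The image is $P+Q$ and the kernel is $(1;1)(P\cap Q)$. Thus,
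\begin{equation}\label{modular}
\lambda(P+Q)+\lambda(P\cap Q)=\lambda(P)+\lambda(Q).
\end{equation}

\begin{proposition}\label{extension}
For each $\rho\in\Rk(R)$, the formula
\begin{equation}\label{lambda}
\lambda_\rho(a(\ker b)):=\rho(a;b)-\rho(b)
\end{equation}
defines a length function. The map $\rho\mapsto\lambda_\rho$ is an isomorphism from $\Rk(R)$ onto the cone of length functions, and $\rho(a)=\lambda_\rho(\im a)$.
\end{proposition}

\begin{proof}
Suppose that $a(\ker b)\subseteq a'(\ker b')$, with $b$ of size $k\times m$. Let us show that
\begin{equation}\label{monotone}
\rho(a;b)+\rho(b')\leq\rho(a';b')+\rho(b).
\end{equation}
This gives both that \eqref{lambda} is well defined and that it satisfies L1.

Let $M=R^{1\times m}/R^{1\times k}b$, and let $y\in M^m$ be the column formed by the classes of the standard basis rows. Every column over $M$ has the form $py$ for a matrix $p$ over $R$, and $py=0$ if and only if $p$ is a left multiple of $b$. Since $by=0$, the assumed inclusion provides $p$ such that $a'py=ay$ and $b'py=0$. That is,
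\[
a'p=a+qb\quad\hbox{and}\quad b'p=rb
\]
for some matrices $q$ and $r$. A column operation, two row operations, and permutations of the blocks now give
\[
\begin{pmatrix}a'&0\\ b'&0\\ 0&b\end{pmatrix}
\longrightarrow
\begin{pmatrix}a'&a'p\\ b'&b'p\\ 0&b\end{pmatrix}
\longrightarrow
\begin{pmatrix}a'&a\\ b'&0\\ 0&b\end{pmatrix}
\longrightarrow
\begin{pmatrix}a&a'\\ b&0\\ 0&b'\end{pmatrix}.
\]
The value of $\rho$ on the first matrix is the right side of \eqref{monotone}, by R2. Its value on the last is at least the left side, by R3. This proves \eqref{monotone}.

Let $P=a(\ker b)$. By \eqref{imker},
\[
\lambda_\rho(cP)+\lambda_\rho(P\cap\ker c)
=\rho(ca;b)-\rho(b)+\rho(a;ca;b)-\rho(ca;b).
\]
Each of $(a;ca;b)$ and $(a;b)$ is a left multiple of the other. So the right side equals $\lambda_\rho(P)$, which proves L2. Taking $b=0$ in \eqref{lambda} gives $\rho(a)=\lambda_\rho(\im a)$. The map $\rho\mapsto\lambda_\rho$ is therefore injective, and it clearly preserves sums and positive scalar multiples.

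Finally, let $\lambda$ be a length function and set $\rho(x)=\lambda(\im x)$. Then $\rho(xy)\leq\rho(x)$ by L1 and $\rho(xy)\leq\rho(y)$ by L2. Let $P$ be the image of $\left(\begin{smallmatrix}x&z\\0&y\end{smallmatrix}\right)$ and let $c=(0,1)$. Then $cP=\im y$, while $P\cap\ker c$ contains $\im x\oplus0$ and equals it if $z=0$. This gives R2 and R3. Applying L2 to $\im(a;b)$ and $c=(0,1)$, we get $\rho(a;b)=\rho(b)+\lambda(a(\ker b))$. Hence $\lambda=\lambda_\rho$.
\end{proof}

Let us record Sylvester's inequality. If $x$ has $m$ columns, then L2 gives
\begin{equation}\label{sylvester}
\rho(y)-\rho(xy)=\lambda_\rho(\im y\cap\ker x)\leq\lambda_\rho(\ker x)=m\rho(1)-\rho(x).
\end{equation}

\subsection{Infima}
The next proof combines the usual formula for the infimum of two measures with the refinement of chains familiar from the Jordan--H\"older theorem.

\begin{proposition}\label{lattice}
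$\Rk(R)$ is a lattice cone.
\end{proposition}

\begin{proof}
By Proposition \ref{extension}, it suffices to find the infimum of two length functions $\lambda$ and $\mu$. For definable subspaces $P\subseteq Q$, set
\begin{align*}
m(P,Q)&=\min\big(\lambda(Q)-\lambda(P),\ \mu(Q)-\mu(P)\big),\\
\nu(P,Q)&=\inf\sum_{i=1}^r m(P_{i-1},P_i),
\end{align*}
where the infimum runs over all finite chains $P=P_0\subseteq\dots\subseteq P_r=Q$ of definable subspaces. Set $\nu(P)=\nu(0,P)$. We claim that
\begin{equation}\label{nuadd}
\nu(Q)=\nu(P)+\nu(P,Q)\quad\hbox{for }P\subseteq Q.
\end{equation}
Concatenation of chains gives the inequality $\leq$. For the reverse inequality, let $(Q_i)$ be a chain from $0$ to $Q$. Then $(Q_i\cap P)$ is a chain from $0$ to $P$, and $(Q_i+P)$ is a chain from $P$ to $Q$. By \eqref{modular}, each increment of $\lambda$ along $(Q_i)$ is the sum of the corresponding increments along these two chains. The same holds for $\mu$. Therefore,
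\[
m(Q_{i-1},Q_i)\geq m(Q_{i-1}\cap P,Q_i\cap P)+m(Q_{i-1}+P,Q_i+P).
\]
Summing over $i$ proves \eqref{nuadd}.

Let us show that $\nu$ satisfies L2. Set $K=P\cap\ker c$. By Lemma \ref{closure}, the maps $P'\mapsto cP'$ and $S\mapsto P\cap c^{-1}S$ are mutually inverse, inclusion preserving bijections between the definable subspaces $K\subseteq P'\subseteq P$ and the definable subspaces $S\subseteq cP$. They preserve the increments of $\lambda$, because $\lambda(P')=\lambda(cP')+\lambda(K)$, and likewise those of $\mu$. Hence $\nu(K,P)=\nu(cP)$, and L2 follows from \eqref{nuadd}.

Since $0\leq\nu(P,Q)\leq m(P,Q)$, equation \eqref{nuadd} shows that $\nu$, $\lambda-\nu$, and $\mu-\nu$ satisfy L1. They satisfy L2 as well. Thus $\nu$ is a length function and $\nu\sqsubseteq\lambda,\mu$.

Let $\kappa$ be any length function with $\kappa\sqsubseteq\lambda,\mu$. Then $\kappa(Q)-\kappa(P)\leq m(P,Q)$ for all $P\subseteq Q$. Summing along chains, we get $\kappa(Q)-\kappa(P)\leq\nu(P,Q)=\nu(Q)-\nu(P)$. So $\nu-\kappa$ is a length function, that is, $\kappa\sqsubseteq\nu$.
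\end{proof}

\section{The unital case}\label{unital}

\subsection{Implementing Cuntz comparison}
In a C$^*$-algebra $B$ of stable rank one, $a\precsim b$ implies that $\overline{aB}$ embeds in $\overline{bB}$, and Cuntz equivalence implies that the two modules are isomorphic \cite[Theorem 3]{CEI}. This description breaks down for general $B$ (see \cite{BC}). The proof in \cite{CEI} is an intertwining argument in which stable rank one supplies the unitaries. We obtain the unitaries instead from the familiar $2\times2$ rotation trick. The point is that a single spare coordinate serves any number of copies of $a$, since it is vacated after each use.

\begin{lemma}\label{rotation}
Let $J$ be a closed right ideal of a C$^*$-algebra $B$. Let $s$ and $t$ be columns of length $N$ over $J$ with $s^*t=0$, and let $e\in B$ satisfy $s^*se=t^*te=e$. Then
\[
w(s,t):=\exp\Big(\frac\pi2(ts^*-st^*)\Big)
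\]
is a unitary in $\M_N(B^\sim)$ with $w(s,t)se=te$. It fixes every column $r$ with $s^*r=t^*r=0$, and the entries of $w(s,t)^{\pm1}-1$ lie in $J$.
\end{lemma}

\begin{proof}
The matrix $h=ts^*-st^*$ is skew-adjoint and has entries in $J$. We have $hse=te$ and $hte=-se$, whence $\exp(\theta h)se=(\cos\theta)se+(\sin\theta)te$. Also, $hr=0$ for $r$ as in the statement.
\end{proof}

\begin{theorem}\label{implement}
Let $B$ be a C$^*$-algebra, let $a,b\in B^+$ satisfy $a\precsim b$, and let $n\geq1$. Then there exists an $(n+1)\times n$ matrix $z$ with entries in $\overline{bB}$ such that $z^*z=a\otimes1_n$.
\end{theorem}

\begin{proof}
Set $J=\overline{bB}$. For $k\geq0$, choose a continuous function $f_k\colon[0,\infty)\to[0,1]$ equal to $0$ on $[0,2^{-k-1}]$ and to $1$ on $[2^{-k},\infty)$. Set $e_k=f_k(a)$. Then $e_le_k=e_k$ for $l>k$, and $e_ka^{1/2}\to a^{1/2}$.

For each $k$ there exists $v_k\in J$ with $v_k^*v_k=e_{k+1}$. Indeed, let $\epsilon=2^{-k-3}$ and write $(a-\epsilon)_+=r^*br$ by W2. Take $v_k=b^{1/2}rg(a)$, where $g\geq0$ is continuous, vanishes at $0$, and satisfies $g(t)^2(t-\epsilon)_+=f_{k+1}(t)$. Notice that
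\[
v_k^*v_ke_k=v_{k+1}^*v_{k+1}e_k=e_k.
\]

Let $\delta_0,\dots,\delta_n$ be the standard columns of length $n+1$. Let $V_k$ be the matrix with columns $\delta_1v_k,\dots,\delta_nv_k$. For $1\leq i\leq n$, set
\[
u_{k,i}=w(\delta_0v_k,\delta_iv_{k+1})\,w(\delta_iv_k,\delta_0v_k).
\]
By Lemma \ref{rotation}, $u_{k,i}$ maps $\delta_iv_ke_k$ to $\delta_iv_{k+1}e_k$, and it fixes every column whose entries in positions $0$ and $i$ vanish. Hence the unitary $U_k=u_{k,1}\cdots u_{k,n}$ satisfies
\[
U_kV_ke_k=V_{k+1}e_k,
\]
where $e_k$ multiplies every entry on the right.

Set $Z_k=U_0^*U_1^*\cdots U_{k-1}^*V_k$. The entries of $Z_k$ lie in $J$, and $Z_k^*Z_k=e_{k+1}\otimes1_n$. We have $Z_{k+1}e_k=Z_ke_k$ for all $k$, and so $Z_le_k=Z_ke_k$ for all $l\geq k$. It follows that
\[
\|(Z_l-Z_k)a^{1/2}\|\leq2\|a^{1/2}-e_ka^{1/2}\|\quad\hbox{for }l\geq k.
\]
Thus $Z_ka^{1/2}$ converges to a matrix $z$ over $J$, and $z^*z=\lim_k(a^{1/2}e_{k+1}a^{1/2})\otimes1_n=a\otimes1_n$.
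\end{proof}

\subsection{Dimension functions among rank functions}
Let $A$ be a unital C$^*$-algebra. For matrices $x$ and $y$ over $A$ with the same number of rows, let us write $x\lhd y$ if $x=\lim_iyq_i$ for some matrices $q_i$.

\begin{proposition}\label{characterization}
A function $\rho$ on the matrices over $A$ is a dimension function if and only if it is a rank function and
\begin{equation}\label{closedrange}
\rho(x,y)=\rho(y)\quad\hbox{whenever }x\lhd y.
\end{equation}
\end{proposition}

\begin{proof}
Let $\rho$ be a dimension function. Axioms R1 and R2 are clear. For R3 (cf.\ \cite{HL}), observe that
\[
\begin{pmatrix}1&0\\0&t^{-1}\end{pmatrix}
\begin{pmatrix}x&z\\0&y\end{pmatrix}
\begin{pmatrix}1&0\\0&t\end{pmatrix}
=\begin{pmatrix}x&tz\\0&y\end{pmatrix}\longrightarrow x\oplus y
\quad\hbox{as }t\to0.
\]
If $x=\lim_iyq_i$, then $(x,y)=\lim_iy(q_i,1)$. So $[(x,y)]=[y]$, which gives \eqref{closedrange}.

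Conversely, let $\rho$ be a rank function satisfying \eqref{closedrange}. Since $\rho(x)\leq\rho(x,y)$, we have
\begin{equation}\label{lhdmono}
\rho(x)\leq\rho(y)\quad\hbox{whenever }x\lhd y.
\end{equation}
Every matrix satisfies $x\lhd xx^*$. Hence $\rho(x)\leq\rho(xx^*)\leq\rho(x^*)$, and by symmetry
\[
\rho(x)=\rho(x^*)=\rho(x^*x).
\]
Now suppose that $x\precsim y$. After adjoining zeros, we may regard $a=x^*x$ and $b=y^*y$ as elements of one algebra $B=\M_m(A)$, and $a\precsim b$ there. Given $n$, let $z$ be as in Theorem \ref{implement}. Then $z\lhd b\otimes1_{n+1}$. By \eqref{lhdmono},
\[
n\rho(x)=\rho(z^*z)=\rho(z)\leq\rho(b\otimes1_{n+1})=(n+1)\rho(y).
\]
Since $n$ is arbitrary, $\rho(x)\leq\rho(y)$. So $\rho$ induces an order preserving map on $\W(A)$, which is additive by R2.
\end{proof}

\begin{theorem}\label{unitalcase}
If $A$ is a unital C$^*$-algebra, then $\DF(A)$ is a Choquet simplex.
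\end{theorem}

\begin{proof}
Every rank function satisfies $\rho(x,y)-\rho(y)\geq0$, by R1. So if a sum of two rank functions satisfies \eqref{closedrange}, then both summands do. By Proposition \ref{characterization}, the dimension functions form a hereditary subcone of $\Rk(A)$. This subcone is a lattice cone by Proposition \ref{lattice} and Subsection \ref{simplices}, and $\DF(A)$ is a compact base for it.
\end{proof}

\section{The general case}\label{general}

\subsection{Two reductions}
We first replace the pair $(A,u)$ by a hereditary subalgebra of $A\otimes\K$.

\begin{lemma}\label{tohereditary}
Let $A$ be a C$^*$-algebra, $s\in(A\otimes\K)^+$, and $D=\overline{s(A\otimes\K)s}$. The inclusion of $D$ induces an isomorphism of ordered semigroups from $\W(D)$ onto $\Cu(A)_{[s]}$.
\end{lemma}

\begin{proof}
The induced map is an order embedding by W1. Its range lies in $\Cu(A)_{[s]}$, because $s\otimes1_m$ is strictly positive in $\M_m(D)$. Let $a\in(A\otimes\K)^+$ satisfy $[a]\leq m[s]$. Apply Theorem \ref{implement} in $\M_m(A\otimes\K)$ to $a\oplus0$ and $b=s\otimes1_m$, with $n=1$. The resulting matrix $z$ satisfies $[a]=[z^*z]=[zz^*]$ and $zz^*\in\M_{2m}(D)$.
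\end{proof}

\begin{corollary}\label{hereditary}
Let $A$ be a C$^*$-algebra. If $x\in\Cu(A)$, $y\in\W(A)$, and $x\leq y$, then $x\in\W(A)$.
\end{corollary}

\begin{proof}
Write $y=[s]$ with $s\in\M_m(A)^+$. The algebra $D$ of the lemma is then contained in $\M_m(A)$.
\end{proof}

Next we add a unit. The following lemma does for states what \cite[Lemma 3.2.1]{robert} does for morphisms of $\Cu^\sim$. The algebra $D^\sim$ is obtained by adjoining a new unit, whether or not $D$ is unital.

\begin{lemma}\label{addunit}
Let $D$ be a C$^*$-algebra with a strictly positive element $s$. Let $S$ be the set of additive, order preserving maps $d\colon\W(D)\to[0,\infty)$ with $d(s)=1$. Then
\[
F=\{d\in\DF(D^\sim)\mid d(s)=1\}
\]
is a closed face of $\DF(D^\sim)$, and restriction is an affine homeomorphism from $F$ onto $S$.
\end{lemma}

\begin{proof}
The set $F$ is a closed face because $d(s)\leq1$ on $\DF(D^\sim)$.

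For a matrix $c$ over $D^\sim$ with $m$ columns, write $cs$ for $c(s\otimes1_m)$. This is a matrix over $D$. Suppose that $x$ is a matrix over $D$ and that $x=\lim_ip_icq_i$, with $p_i$ and $q_i$ over $D^\sim$. Using an approximate unit, we may take $p_i$ and $q_i$ over $D$. Since $sD$ is dense in $D$, we may further take $q_i=(s\otimes1_m)q_i'$, with $q_i'$ over $D$. We have shown that $x\precsim c$ over $D^\sim$ implies $x\precsim cs$ over $D$.

Since also $cs\precsim c$, it follows that $\theta([c])=[cs]$ is a well defined, order preserving map from $\W(D^\sim)$ to $\W(D)$, and that $\theta([c])=[c]$ for $c$ over $D$. The map $\theta$ is additive and $\theta([1])=[s]$. Thus every $d\in S$ is the restriction of $d\circ\theta\in F$.

If $d\in F$, then \eqref{sylvester} gives $m-d(cs)\leq m-d(c)$. Hence $d(c)=d(cs)$, and $d$ is determined by its restriction. So restriction is a continuous affine bijection between compact Hausdorff spaces.
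\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
The first statement is Theorem \ref{unitalcase}. For the second, write $u=[s]$ with $s\in(A\otimes\K)^+$, and let $D$ be as in Lemma \ref{tohereditary}. By Lemmas \ref{tohereditary} and \ref{addunit}, $\St(A,u)$ is affinely homeomorphic to a closed face of $\DF(D^\sim)$. The latter is a Choquet simplex by Theorem \ref{unitalcase}, and hence so is the face.
\end{proof}

\section{A simple counterexample to the density conjecture}\label{simple}

Here we prove Theorem \ref{counter}. We construct a decreasing sequence of projections $q_j$, all of trace close to $1$, such that $j$ copies of $q_j$ do not dominate the unit in $\mathrm K_0$. The Chern class obstructions, and the maps of types I and II below, are modelled on Villadsen's constructions in \cite{villadsen1} and \cite{villadsen2}. Non-uniform behaviour of a similar kind was used by Robert and R\o rdam in \cite{RR} to produce characters on ultraproducts of simple C$^*$-algebras (see also \cite{APRTultra}).

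\subsection{Building blocks}
Let $E$ be a non-zero smooth Hermitian vector bundle over a closed connected manifold $X$, and let $\End(E)$ be the C$^*$-algebra of its continuous endomorphisms. We identify $\mathrm K_0(\End(E))$ with $\mathrm K^0(X)$. The positive elements are the classes of vector bundles, and $[1]=[E]$.

For $\xi\in\mathrm K^0(X)$, let $\deg\xi$ be the largest $i$ for which the Chern class $c_i(\xi)\in\mathrm H^{2i}(X;\Q)$ is non-zero. Let us call $\xi$ \emph{obstructed} if
\[
0\leq\rank\xi<\deg\xi.
\]
An obstructed class is not positive, because the Chern classes of a vector bundle vanish above its rank.

We use three types of unital embeddings $\phi\colon\End(E)\to\End(E')$, where $E'$ is a bundle over a closed connected manifold $X'$. Each comes with a continuous surjection $\pi\colon X'\to X$ such that $f(\pi(x'))$ is a direct summand of $\phi(f)(x')$ for all $f$ and $x'$. In their description, $\xi$ is an obstructed class of rank $r$.

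\emph{Type I.} Fix a list $x_1,\dots,x_t$ of points of $X$, with repetitions allowed, and $m\geq1$. Let $X'=X^m$, with coordinate projections $\pi=\pi_1,\pi_2,\dots,\pi_m$. Set
\[
E'=\bigoplus_{i=1}^m\pi_i^*E\oplus\bigoplus_{i=1}^tE_{x_i},\qquad
\phi(f)=\bigoplus_{i=1}^m(f\circ\pi_i)\oplus\bigoplus_{i=1}^tf(x_i),
\]
where the fibres $E_{x_i}$ are regarded as trivial bundles. The image of $\xi$ has rank $(m+t)r$. By the K\"unneth formula, its degree is $m\deg\xi\geq mr+m$. So it is obstructed if $m>tr$.

\emph{Type II.} Fix $x\in X$ and $t,m\geq1$. Let $X'=X\times\C\mathrm P^m$, let $\pi$ be the first projection, and let $L$ be the pull-back to $X'$ of the tautological line bundle. Set
\[
E'=\pi^*E\oplus(E_x\otimes L)^{\oplus t},\qquad
\phi(f)=(f\circ\pi)\oplus(f(x)\otimes1_L)^{\oplus t}.
\]
The image of $\xi$ is $\pi^*\xi+tr[L]$. It has rank $r+tr$ and total Chern class $\pi^*c(\xi)\,(1+c_1(L))^{tr}$. If $m\geq tr$, its degree is $\deg\xi+tr$, and so it is obstructed.

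\emph{Type III.} Fix a smooth subbundle $H\subseteq E$ of rank $n$, and $k\geq2$ with $n-k\geq\frac12\rank E$. Let $\pi\colon X'\to X$ be the Grassmann bundle of $k$-planes in $H$. Set $E'=\pi^*E$ and $\phi(f)=f\circ\pi$. By the Leray--Hirsch theorem, $\pi^*$ is injective on cohomology. So the image of $\xi$ is obstructed.

Maps of type III also create a new obstructed class.

\begin{lemma}\label{newclass}
For a map of type III, let $H'\subseteq\pi^*H$ be the orthogonal complement of the tautological $k$-plane bundle. Then $k[H']-[E']$ is obstructed.
\end{lemma}

\begin{proof}
The rank of this class is $k(n-k)-\rank E$, which is non-negative and less than $k(n-k)$. Restrict to a fibre of $\pi$, that is, to the Grassmannian of $k$-planes in $\C^n$. There $E'$ is trivial and $H'$ is the universal quotient bundle. So the Chern class of index $k(n-k)$ restricts to the Euler class of $(H')^{\oplus k}$. This Euler class is non-zero: $k$ linearly independent vectors of $\C^n$ define a section of $(H')^{\oplus k}$ that vanishes only at their span, and does so transversally. Hence the degree is at least $k(n-k)$.
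\end{proof}

\subsection{The inductive limit}
We may assume that $\delta<1/2$. Let us construct algebras $A_j=\End(E_j)$ over manifolds $X_j$, unital embeddings $A_j\subseteq A_{j+1}$, and projections $q_j\in A_j$ onto smooth subbundles, such that
\begin{enumerate}
\item[(a)] $q_{j+1}\leq q_j$ and $\rank q_j>(1-\delta)\rank E_j$;
\item[(b)] the class $i[q_i]-[1]$ is obstructed in $\mathrm K_0(A_j)$ whenever $2\leq i\leq j$.
\end{enumerate}
Start with $A_1=\C$ and $q_1=1$. Fix a metric on each $X_j$ as it is constructed. The embedding of $A_j$ in $A_{j+1}$ is the composition of three maps, whose surjections compose to a surjection $X_{j+1}\to X_j$.

\emph{Step 1.} Choose a finite set $F_j\subseteq X_j$ whose image in $X_i$ is $1/j$-dense for every $i\leq j$. Choose $l_j$ such that $E_j$ embeds in the trivial bundle of rank $l_j$. Apply a map of type I in which each point of $F_j$ is listed $l_j$ times. Take $m$ large enough that the finitely many classes in (b) remain obstructed.

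\emph{Step 2.} Apply a map of type II with $t\geq j$. Let $E$ be the resulting bundle and $H\subseteq E$ the range of the image of $q_j$. The ratio $\rank H/\rank E$ equals $\rank q_j/\rank E_j$, while $\rank E\to\infty$ as $t\to\infty$. So we can choose $t$ such that
\[
\rank H-(j+1)>(1-\delta)\rank E.
\]
Then take $m$ large enough that the classes in (b) remain obstructed.

\emph{Step 3.} Apply the map of type III given by $H$ and $k=j+1$. Let $q_{j+1}$ be the projection onto $H'$.

Property (a) holds by the choice of $t$ in Step 2, and (b) holds by Lemma \ref{newclass}. Set $A=\varinjlim A_j$.

\begin{proposition}\label{limit}
The algebra $A$ is simple, has a unique tracial state, and has stable rank one.
\end{proposition}

\begin{proof}
Let $f\in A_i$ be non-zero. For large $j$, some point of $F_j$ lies over a point of $X_i$ at which $f$ does not vanish. After Step 1 of stage $j$, the image of $f$ vanishes nowhere, and so it is full. Since every non-zero closed ideal of $A$ contains a non-zero element of some $A_i$, the algebra $A$ is simple.

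Each $A_j$ has tracial states, and hence so does $A$. The tracial states of a building block are the integrals of the normalized fibrewise trace. If $f\in A_j$, then after Step 2 of stage $j$ the normalized fibrewise trace of its image has oscillation at most $2\|f\|/(j+1)$. Thus any two tracial states of $A$ differ at $f$ by at most this amount. Fixing $f$ and letting $j\to\infty$ shows that they agree.

Let us prove that $A$ has stable rank one. Let $f\in A_i$ be non-invertible and let $\epsilon>0$. Then $f$ is singular at some point of $X_i$. So, for large $j$, there is $x\in F_j$ such that the value at $x$ of $f$, now regarded in $A_j$, is within $\epsilon$ of a singular matrix $c$. In the image of $f$ under Step 1 of stage $j$, replace the $l_j$ evaluations at $x$ by $c$. Up to invertible factors, $c$ has the form $c'\oplus0$ with a $1\times1$ zero block. So, up to invertible factors, the perturbed element has the form
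\[
g=g_1\oplus\dots\oplus g_N\oplus0_\Theta.
\]
Here $\Theta$ is the trivial bundle of rank $l_j$, and each $g_p$ is an endomorphism of a bundle $G_p$ that embeds in $\Theta$.

The element $g$ is the product over $p$ of the elements that act as $g_p\oplus0$ on $G_p\oplus\Theta$ and as the identity on the other summands. Write $\Theta\cong G_p\oplus G_p'$. Then $g_p\oplus0$ is the product of the unitary that exchanges the two copies of $G_p$ and an element of square zero. It is therefore a limit of invertible elements of $\End(G_p\oplus\Theta)$. It follows that $g$ is a limit of invertible elements. Since $\epsilon$ is arbitrary, $f$ is a limit of invertible elements of $A$.
\end{proof}

\subsection{A second dimension function}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $A$ be the algebra just constructed and $\tau$ its tracial state. Since $A$ is nuclear, $\LDF(A)=\{d_\tau\}$. Set
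\[
a=\sum_{j=1}^\infty2^{-j}(1-q_j).
\]
The projections $1-q_j$ increase. So (a) gives $d_\tau(a)=\sup_j\tau(1-q_j)\leq\delta$.

\emph{Claim.} If $n[a]\leq m[1]$ in $\W(A)$, with $m,n\geq0$, then $n\leq m$.

\emph{Proof of claim.} Otherwise $n[a]\leq(n-1)[1]$ for some $n\geq1$. Adding $[a]\leq[1]$ if necessary, we may assume that $n\geq2$. Then $n[1-q_n]\leq(n-1)[1]$. For projections, Cuntz comparison is Murray--von Neumann subequivalence. Hence
\[
(n-1)[1]-n[1-q_n]=n[q_n]-[1]
\]
is positive in $\mathrm K_0(A)$, and so in $\mathrm K_0(A_j)$ for some $j\geq n$. This contradicts (b), and the claim is proved.

Let $G$ be the Grothendieck group of $\W(A)$, ordered by declaring $y-x\geq0$ if $x+z\leq y+z$ for some $z\in\W(A)$. The class $[1]$ is an order unit, and $G\neq0$ because $d_\tau$ induces a state on it. By the Hahn--Banach theorem for ordered groups \cite[Proposition 4.7]{goodearl}, there is a state $d$ on $(G,[1])$ such that
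\[
d([a])=\inf\{m/n\mid m\in\Z,\ n\geq1,\ n[a]\leq m[1]\hbox{ in }G\}.
\]
This state defines an element of $\DF(A)$. Suppose that $n[a]\leq m[1]$ in $G$. Applying $d_\tau$ shows that $m\geq0$. Choose $z\in\W(A)$ with $n[a]+z\leq m[1]+z$, and $l$ with $z\leq l[1]$. Iterating the first inequality, we get
\[
kn[a]\leq kn[a]+z\leq km[1]+z\leq(km+l)[1]\quad\hbox{for all }k\geq1.
\]
By the claim, $kn\leq km+l$ for all $k$, and so $n\leq m$. Since $[a]\leq[1]$, we conclude that $d(a)=1$.
\end{proof}

\section{The regular ring of a C$^*$-algebra}\label{regularring}

Let $A$ be a unital C$^*$-algebra. For $d\in\DF(A)$, let $\lambda_d$ be the length function given by Proposition \ref{extension}. We show that, as measured by the functions $\lambda_d$, every definable subspace has a complement. This leads to a regular ring.

\subsection{Orthogonal complements}

\begin{lemma}\label{complement}
For every definable subspace $P$ of size $n$ there is a definable subspace $P^\perp$ of size $n$ such that, for all $d\in\DF(A)$,
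\[
\lambda_d(P\cap P^\perp)=0\quad\hbox{and}\quad\lambda_d(P+P^\perp)=n.
\]
\end{lemma}

\begin{proof}
Write $P=a(\ker b)$ and set
\[
P^\perp=(a^*)^{-1}(\im b^*)=(1,0)(\ker(a^*,b^*)).
\]
Since $(a^*,b^*)=(a;b)^*$, formula \eqref{lambda} and a row operation give
\[
\lambda_d(P^\perp)=n+d(b^*)-d(a^*,b^*)=n-\lambda_d(P).
\]
By \eqref{modular}, it remains to prove that $\lambda_d(P\cap P^\perp)=0$. Set
\[
c=(a,0),\qquad T=\begin{pmatrix}a^*a&b^*\\ b&0\end{pmatrix},\qquad
\Sigma=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Then $P\cap P^\perp=c(\ker T)$. For every $\epsilon>0$,
\[
2c^*c=\Sigma T+T\Sigma\leq\epsilon+\epsilon^{-1}T^2.
\]
The contractions $g_t=t(t+T^2)^{-1}$ satisfy $Tg_t\to0$ as $t\downarrow0$. The last inequality then shows that $cg_t\to0$. Since $1-g_t$ is a left multiple of $T$, the matrix $c$ is a limit of left multiples of $T$. Thus $[(c;T)]=[T]$, and $\lambda_d(c(\ker T))=0$ by \eqref{lambda}.
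\end{proof}

\subsection{Construction of the ring}
We use two standard facts about abelian categories.

First, the quotients $Q/P$ of definable subspaces, regarded as functors from left $A$-modules to abelian groups, form an abelian category $\mathcal A$. Its morphisms are the natural transformations, and its kernels and cokernels are computed module by module. The subobjects of $Q/P$ are the functors $S/P$ with $S$ definable and $P\subseteq S\subseteq Q$ (see \cite[Sections 3.2 and 10.2]{prest}).

Second, let $\mathcal N$ be a class of objects of $\mathcal A$ closed under subobjects, quotients, and extensions. Then there is an abelian quotient category $\mathcal A/\mathcal N$, with the same objects, and an exact functor $\mathcal A\to\mathcal A/\mathcal N$ that annihilates exactly $\mathcal N$. Subobjects in the quotient come from subobjects in $\mathcal A$. A function that is additive on short exact sequences and vanishes on $\mathcal N$ remains additive on the quotient (see \cite[Chapter III]{gabriel}).

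\begin{theorem}\label{regular}
Let $A$ be a unital C$^*$-algebra. There exist a von Neumann regular ring $R$ and a unital ring homomorphism $\phi\colon A\to R$ such that $\rho\mapsto\rho\circ\phi$ is an affine homeomorphism from the set of normalized rank functions on $R$, with the topology of pointwise convergence, onto $\DF(A)$.
\end{theorem}

\begin{proof}
If $\DF(A)$ is empty, take $R=0$. Otherwise, for $d\in\DF(A)$ set $\lambda_d(Q/P)=\lambda_d(Q)-\lambda_d(P)$. This depends only on the isomorphism class of $Q/P$. Indeed, the graph of an isomorphism $Q/P\to Q'/P'$ has the form $\Gamma/(P\oplus P')$ with $\Gamma$ definable. Applying L2 to $\Gamma$ and the two coordinate projections gives
\[
\lambda_d(Q)+\lambda_d(P')=\lambda_d(\Gamma)=\lambda_d(Q')+\lambda_d(P).
\]
It follows that $\lambda_d$ is non-negative and additive on the short exact sequences of $\mathcal A$. So the class $\mathcal N$ of objects on which every $\lambda_d$ vanishes is closed under subobjects, quotients, and extensions. From now on we work in $\mathcal A/\mathcal N$.

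Let $U$ be the functor $M\mapsto M$ and let $R$ be its endomorphism ring in $\mathcal A/\mathcal N$. Left multiplication defines $\phi\colon A\to R$. Matrices over $R$ are the same as morphisms $U^m\to U^n$. By Lemma \ref{complement}, every subobject of every $U^n$ is a direct summand. Thus each matrix $f$ over $R$ has complemented kernel and image, and so $f=fgf$ for some $g$. In particular, $R$ is regular. Moreover, $\im f'\subseteq\im f$ implies $f'=fgf'$, and $\ker f\subseteq\ker f'$ implies $f'=f'gf$. Hence a rank function on $R$ takes equal values on matrices with equal images, and also on matrices with equal kernels.

Let $\rho$ be a normalized rank function on $R$. If $x\lhd y$, then $\im(x,y)/\im y$ belongs to $\mathcal N$. So $\phi(x,y)$ and $\phi(y)$ have equal images, and $\rho\circ\phi$ satisfies \eqref{closedrange}. By Proposition \ref{characterization}, $\rho\circ\phi\in\DF(A)$.

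Given $d\in\DF(A)$, set $\rho(f)=\lambda_d(\im f)$. Axioms R1--R3 follow from the additivity and non-negativity of $\lambda_d$, exactly as in the last paragraph of the proof of Proposition \ref{extension}. Since $\rho\circ\phi=d$, the map in the statement is surjective.

Let us show that it is injective. Let $\rho$ be a rank function on $R$ and $f$ a matrix over $R$. The image of $f$ is represented by a definable subspace $a(\ker b)$. Choose an idempotent matrix $e$ over $R$ with image $\ker\phi(b)$, and set $h=\phi(a)e$. Then $\im f=\im h$. The matrices $\phi(b)$ and $1-e$ have equal kernels, and so do $\phi(a;b)$ and $(h;1-e)$. Each of $(h;1-e)$ and $h\oplus(1-e)$ is a right multiple of the other. Therefore,
\[
\rho(f)=\rho(h)=\rho(h;1-e)-\rho(1-e)=\rho(\phi(a;b))-\rho(\phi(b)).
\]
So $\rho$ is determined by $\rho\circ\phi$. The map $\rho\mapsto\rho\circ\phi$ is thus a continuous affine bijection between compact Hausdorff spaces, and hence a homeomorphism.
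\end{proof}

\end{document}
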